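\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\overline{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hc}{\mathsf{H}^\circ}
\newcommand{\Hb}{\mathsf{H}^\bullet}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Lat}{\mathsf{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lang}{\left\langle}
\newcommand{\rang}{\right\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newcommand{\pp}{\par\medskip\refstepcounter{subsection}\noindent{\bf\thesubsection}\quad}
\newcommand{\ppp}{\par\medskip\refstepcounter{subsubsection}\noindent{\bf\thesubsubsection}\quad}

\begin{document}
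\title{Spin Hodge integrals and an elliptic\\ Gopakumar--Mari\~no--Vafa formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gopakumar--Mari\~no--Vafa formula evaluates special cubic Hodge integrals as character sums in which hook lengths enter through the hyperbolic sine. We extend it to moduli spaces of $r$--spin curves. The original formula occurs for $r=1$. For $r=3,4,6$, the hyperbolic sine is replaced by the Weierstrass $\sigma$--function, and additional markings move the modulus of the elliptic curve. We determine exactly which special cubic spin Hodge integrals admit a formula of this shape. Versions with several partitions and with arbitrary descendents conclude the paper.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\pp
Fix an integer $r\ge1$. Let $b=(b_1,\dots,b_n)$ be residues modulo $r$, represented in $\{0,\dots,r-1\}$. We write $\M^r_{g,b}$ for the moduli stack of twisted stable curves $(C,p_1,\dots,p_n)$ of genus $g$ with a root
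$$
L^r\cong\omega_{\log}\Big(-\sum b_ip_i\Big),
$$
see \cite{Ch,JPPZ}. The stack is empty unless
\begin{equation}\label{cong}
\sum b_i\equiv 2g-2+n \pmod r,
\end{equation}
in which case it has degree $r^{2g-1}$ over $\M_{g,n}$. The classes $\psi_i$ are pulled back from $\M_{g,n}$.

\pp
By a {\em triple} we mean three integers $(s_1,s_2,s_3)$ satisfying
$$
s_1=1,\qquad s_1+s_2+s_3=r .
$$
Put $k_j=s_j/r$. On the universal curve $\pi$, consider the line bundles
$$
L_j=L^{s_j}\Big(\sum_i\lfloor k_jb_i\rfloor\, p_i\Big).
$$
Their product is $\omega_{\log}$ away from the markings. The class $-R\pi_*L_j$ has rank
\begin{equation}\label{rank}
d_j=g-1-k_j(2g-2+n)+\sum_i\{k_jb_i\},
\end{equation}
where braces denote the fractional part. Let $\mathsf c_j(t)=\sum_m t^mc_m(-R\pi_*L_j)$. For $a\neq0,-1$, define
$$
\Omega=a^{d_2}(a+1)^{d_3}\;\mathsf c_1(1)\;\mathsf c_2\Big(\frac1a\Big)\;\mathsf c_3\Big(-\frac1{a+1}\Big).
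$$
Up to sign, $\Omega$ is the inverse equivariant Euler class of $R\pi_*(L_1\oplus L_2\oplus L_3)$ for the Calabi--Yau weights $(1,a,-a-1)$. We call the integrals of $\Omega$ against $\psi$ classes {\em special cubic spin Hodge integrals}. Classes of this kind appear in Landau--Ginzburg theory, see \cite{CR}.

\pp
For the triple $(1,0,0)$ we have $r=1$, and Mumford's relation gives
$$
\mathsf c_j(t)=1-t\lambda_1+t^2\lambda_2-\cdots
$$
for all $j$. The integrals are then evaluated by the Gopakumar--Mari\~no--Vafa (GMV) formula, proven by Okounkov and Pandharipande \cite{OP} and by Liu, Liu, and Zhou \cite{LLZ}.

The GMV formula has been developed in several directions. Its three--partition form is the topological vertex \cite{LLLZ,MOOP}. Cubic Hodge integrals with unconstrained weights are determined by box counting and a differential equation \cite{MOOP,OP2}. An orbifold version is proven in \cite{RZ}, and formulas for quintuple Hodge integrals are proposed in \cite{GPS}. For spin curves, the integrals of the single factor $\mathsf c_1$ are given by Zvonkine's $r$--ELSV formula \cite{DKPS}, see also \cite{ABDKS2}.

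In the character formulas among these results, the hook lengths enter through rational or trigonometric functions. We will find the elliptic case.

\pp
Let $m$ be a positive integer. Put $z=m/r$ and $A=(a+1)z-\{z\}-\{s_2z\}$, and define
$$
C(m)=a^{\epsilon}\left(\frac{A+1}{z}\right)^{\lfloor\{z\}+\{s_2z\}\rfloor}\binom{A}{\lfloor z\rfloor},
$$
where $\epsilon=1$ if $s_2z\in\Z$ and $\epsilon=0$ otherwise. For a partition $\mu$ with $n$ parts, let $z_i=\mu_i/r$ and
\begin{equation}\label{defH}
\Hc(\mu;u)=\prod_{i=1}^n\mu_i\,C(\mu_i)\ \sum_{g\ge0}u^{2g-2+n}\int_{\M^r_{g,-\mu}}\frac{\Omega}{\prod(1-z_i\psi_i)}\,.
\end{equation}
The two unstable terms vanish unless \eqref{cong} holds. When it does, the integral for $(g,n)=(0,2)$ and the whole term for $(g,n)=(0,1)$ are defined to be
\begin{equation}\label{unst}
\frac{a^{d_2}(a+1)^{d_3}}{r\,(z_1+z_2)}\qquad\text{and}\qquad
\frac1{uz_1}\binom{(a+1)z_1-k_1-k_2}{z_1-k_1}
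\end{equation}
respectively. For nonnegative triples, the second rule is the usual convention $\int_{\M_{0,1}}(1-z\psi)^{-1}=z^{-2}$.

The disconnected series $\Hb(\mu;u)$ is the sum, over set partitions of $\{1,\dots,n\}$, of the products of the series $\Hc$ of the blocks.

\pp
A triple is {\em Euclidean} if each positive $s_j$ divides $r$. Consider the Schwarz--Christoffel integral for the triangle with angles $\pi k_j$,
$$
y=\int_0^v v^{k_1-1}(1-v)^{k_2-1}\,dv .
$$
For Euclidean triples, the inverse function $v(y)$ is meromorphic on $\C$. Let $\Lat$ be its group of periods. The table lists the Euclidean triples, up to the exchange of $s_2$ and $s_3$, and assigns a function $\varphi$ to each.
$$
\begin{array}{c|c|c|c}
\text{triple}&r&\Lat&\varphi(y)\\ \hline
(1,r,-1)&\text{any}&0&y\\
(1,0,0)&1&2\pi i\,\Z&2\sinh(y/2)\\
(1,1,0)&2&2\pi\Z&2\sin(y/2)\\
(1,1,1)&3&\text{hexagonal}&\sigma(y)\\
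(1,1,2)&4&\text{square}&\sigma(y)\\
(1,2,3)&6&\text{hexagonal}&\sigma(y)
\end{array}
$$
Here, $\sigma$ is the Weierstrass function of $\Lat$. The last three rows will be called {\em elliptic}.

\pp
Let $x=\log v+a\log(1-v)$. Let $P\subset\C/\Lat$ be the set of poles of $dx/dy$, and let $\rho_p$ be the residue at $p\in P$. In particular, $\rho_0=r$. We use the notation
$$
\hbar=ru,\qquad \partial=\frac{d}{dy},\qquad \cS(t)=\frac{\sinh(t/2)}{t/2}.
$$
Define
\begin{equation}\label{defG}
\hat x=x+\sum_{p\in P}\rho_p\left(\frac1{\cS(\hbar\partial/\rho_p)}-1\right)\log\varphi(y-p),
\qquad
G(y)=\varphi(y)\,\exp\Big(-\frac1r\,\cS(u\partial)\,\hat x\Big).
\end{equation}
The singularities at $y=0$ cancel, so $G$ is a power series in $y$ and $u^2$. We choose the branch with constant term $r$.

Let $\chi^\lambda_\mu$ denote the characters of the symmetric group. Let $c(\square)$ and $h(\square)$ denote the content and the hook length of a square of $\lambda$.

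\begin{Theorem}[Spin GMV formula]\label{main}
For every Euclidean triple, every $a\ne0,-1$, and every partition $\mu$,
\begin{equation}\label{GMV}
\Hb(\mu;u)=\sum_{|\lambda|=|\mu|}\chi^\lambda_\mu\ \prod_{\square\in\lambda}\frac{G(u\,c(\square))}{\varphi(u\,h(\square))}\,.
\end{equation}
\end{Theorem}

For the triple $(1,0,0)$,
$$
C(m)=a\binom{(a+1)m}{m},\qquad d_2=d_3=g-1,\qquad G(y)=e^{(a+\frac12)y},
$$
and \eqref{GMV} is the GMV formula. Our markings are ordered, so there is no factor $|\Aut\mu|$, in agreement with the operator form in Section 2 of \cite{OP}. In the first row of the table, the right side is of the hypergeometric type studied in \cite{BDKS}. To our knowledge, the elliptic rows have no precedent.

\pp
For elliptic triples, put $\sigma_0=\sigma$ and
$$
\sigma_p(y)=e^{y\sigma'(p)/\sigma(p)}\,\frac{\sigma(p-y)}{\sigma(p)},\qquad p\in P,\ p\neq 0 .
$$
Comparison of the poles of the derivatives and of the expansions at $0$ shows
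\begin{equation}\label{xsig}
x=-r\log r+\sum_{p}\rho_p\log\sigma_p,\qquad
G=r\exp\Big(-\sum_{p\ne0}\frac{\rho_p}{r}\,\frac{\cS(u\partial)}{\cS(\hbar\partial/\rho_p)}\log\sigma_p\Big).
\end{equation}
If the numbers $\rho_p/r$ are integers, $G$ is a finite product. For example, let $r=3$, so that $P=\{0,p,-p\}$ with $v(p)=1$. For $a=1$, we obtain
$$
G(y)=3\,\frac{\sigma_{-p}(y+u/4)\,\sigma_{-p}(y-u/4)}{\sigma_p(y)}\,.
$$

For $r=3$ and general $a$, the expansions
$$
\sigma(3y)=3\Big(y+\frac{y^7}{840}+\cdots\Big),\qquad \log\sigma_{\pm p}(3y)=\mp\frac{y^3}{6}-\frac{y^6}{60}+\cdots
$$
and Theorem \ref{main} give
$$
[u]\,\Hc(2;u)=\frac{2a+1}{72}\Big(5-\frac1{a(a+1)}\Big),\qquad
[u^2]\,\Hc(1,1,1,1;u)=\frac{3a(a+1)-1}{9}\,.
$$
Both values can be checked directly, since $\mathrm{ch}_1(R\pi_*L)$ has degree $\frac1{72}$ on $\M^3_{1,(1)}$ and degree $\frac19$ on $\M^3_{0,(2,2,2,2)}$.

\pp
One would like to have \eqref{GMV} for all triples. Our second result shows that Theorem \ref{main} already covers the full range, even if arbitrary functions of hooks and contents are allowed.

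\begin{Theorem}\label{sharp}
Fix a triple and a number $a\neq0,-1$. Suppose there are nonzero series $\mathsf G_c,\mathsf F_h\in\C((u))$ such that
$$
\Hb(\mu;u)=\sum_{|\lambda|=|\mu|}\chi^\lambda_\mu\prod_{\square\in\lambda}\frac{\mathsf G_{c(\square)}}{\mathsf F_{h(\square)}}
$$
for all $\mu$. Then the triple is Euclidean.
\end{Theorem}

We do not obtain a closed formula of any other shape for the remaining triples.

\pp
The elliptic curves in the table have complex multiplication. The modulus is freed by adding markings of type $-1$. For an elliptic triple, let
$$
\Hc(\mu;u,t)=\prod_{i=1}^n\mu_i\,C(\mu_i)\ \sum_{g,m\ge0}u^{2g-2+n}\,\frac{t^m}{m!}\int_{\M^r_{g,(-\mu,-1,\dots,-1)}}\frac{\Omega}{\prod_{i=1}^n(1-z_i\psi_i)}\,.
$$
There are $m$ new markings, each of which has $z=0$ in \eqref{unst}. Define $\Hb(\mu;u,t)$ by summing over set partitions of $\{1,\dots,n\}$ as before.

\begin{Theorem}\label{heat}
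The series $\Hb(\mu;u,t)$ is given by \eqref{GMV} and \eqref{xsig}, with $\varphi=\sigma_0$, after the substitution
$$
\sigma_p\ \mapsto\ \exp\Big(\frac{rt}2\,\partial^2\Big)\,\sigma_p,\qquad p\in P .
$$
\end{Theorem}

The new functions are theta functions on an elliptic curve whose modulus is a nonconstant fractional linear function of $t$.

\pp
Theorems \ref{main} and \ref{sharp} are proven in Section \ref{s1}, and Theorem \ref{heat} in Section \ref{s2}. In Section \ref{s3}, we place a partition at every point of $P$, and we evaluate the integrals for arbitrary $b_i$ and $z_i$.

The proofs use the topological recursion of \cite{EO}. Eynard \cite{E} obtained the special cubic Hodge class from the recursion by means of the beta integral, and the single factor $\mathsf c_1$ was treated in \cite{LPSZ}. Proposition \ref{spin} below follows these models. We also rely on the $x$--$y$ exchange theorem of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin \cite{ABDKS}, who remark that it simplifies for a holomorphic differential on an elliptic curve. An elliptic spectral curve for a different problem is studied in \cite{ABDKS3}. The $\sigma$--function was found in the one--point invariants of the Witten class of the Fermat cubic by Li, Shen, and Zhou \cite{LSZ}.

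\section{Proof of the spin GMV formula}\label{s1}

\subsection{Strategy}

Both sides of \eqref{GMV} are residues of one system of multidifferentials on a cyclic cover of the line. There are three steps:
\begin{enumerate}
\item[(i)] for every triple, the multidifferentials generate the integrals of $\Omega$,
\item[(ii)] for Euclidean triples, they are obtained from an explicit product,
\item[(iii)] the residues of the product are indexed by sequences of border strips.
\end{enumerate}
The coefficients of both sides in Theorems \ref{main} and \ref{heat} are rational functions of $a$. We therefore assume $a>0$ everywhere except in Section \ref{ssharp}.

\subsection{The spectral curve}

\ppp
Let $\Sigma$ be the nonsingular projective model of
$$
Y^r=v(1-v)^{s_2}.
$$
Let $\ve=e^{2\pi i/r}$, and let $T$ be the automorphism $Y\mapsto\ve Y$. A differential has {\em weight} $b$ if $T^*$ multiplies it by $\ve^b$. We have
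$$
dx=\frac{1-(a+1)v}{v(1-v)}\,dv,\qquad dy=\frac{Y\,dv}{v(1-v)}\,.
$$
The poles of $dx$ are simple and lie over $v=0,1,\infty$. The zeros are the simple zeros $q_j=T^jq_0$ over $v=1/(a+1)$, where $Y(q_0)>0$. Near $q_j$, we use the coordinate $\zeta$ defined by
$$
x=x(q_j)-\zeta^2/2,\qquad d\zeta/dv>0 .
$$
The unique point over $v=0$ is the origin $y=0$. There, $X=e^{x/r}=y/r+\cdots$ is a local coordinate.

Let $B$ be a symmetric bidifferential on $\Sigma$ whose only singularity is a double pole on the diagonal with leading coefficient $1$. After averaging, we may assume $B$ is invariant under $T\times T$.

\ppp
Over $v=0,1,\infty$, the order of $dy$ is $s_j/\gcd(r,s_j)-1$ for $j=1,2,3$ respectively. Hence, {\em the triple is Euclidean if and only if $dy$ has no zeros}.

In the Euclidean case, each positive $k_j$ is the reciprocal of an integer, and the equation $\sum k_j=1$ gives the list of triples in the table. Either $\Sigma$ has genus $1$, or $\Sigma$ is rational and $dy$ has one double pole or two simple poles. In each case, $y$ identifies the complement of the poles of $dy$ with $\C/\Lat$, and $T$ acts by $y\mapsto\ve y$. We then take the invariant bidifferential
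\begin{equation}\label{Bphi}
B=-(\log\varphi)''(y_1-y_2)\,dy_1\,dy_2 .
\end{equation}

\subsection{Topological recursion}

\ppp
Let $\cV$ be the span of the Taylor coefficients of $B(q,\cdot\,)$ at the points $q=q_j$. The elements of $\cV$ are differentials with poles only at the $q_j$ and without residues. They are determined by their principal parts. Let $\xi_j\in\cV$ have principal part $d\zeta/\zeta^2$ at $q_j$ and no other pole.

Set $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$. For $2g-2+n>0$, the recursion defines symmetric tensors $\omega_{g,n}\in\cV^{\otimes n}$. They are characterized by the {\em loop equations}: if $q\mapsto\bar q$ is the involution $\zeta\mapsto-\zeta$, then
\begin{gather}
\frac{\omega_{g,n}(q,I)+\omega_{g,n}(\bar q,I)}{dx(q)}\,,\label{loop1}\\
\frac1{dx(q)^2}\Big(\omega_{g-1,n+1}(q,\bar q,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,|I_1|+1}(q,I_1)\,\omega_{g_2,|I_2|+1}(\bar q,I_2)\Big)\label{loop2}
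\end{gather}
are regular at $q=q_j$. See Section 2 of \cite{ABDKS}, where the differentials are $(-1)^n$ times ours.

\ppp
For a differential $\theta$ meromorphic at $q_j$, define the Gaussian transform $\lang\theta\rang_j\in\C((\psi))$ termwise by
$$
\zeta^{2k}d\zeta\mapsto(2k-1)!!\,\psi^k,\qquad \zeta^{2k+1}d\zeta\mapsto0,\qquad k\in\Z .
$$
The double factorial is extended to negative arguments by its recurrence. The operator $D\theta=d(\theta/dx)$ satisfies
\begin{equation}\label{parts}
\lang D\theta\rang_j=-\psi^{-1}\lang\theta\rang_j,\qquad
\Res_0\, e^{-zx}D\theta=z\,\Res_0\, e^{-zx}\theta\quad(rz\in\Z).
\end{equation}

We will use the formula of \cite{E,DOSS}, which is local at the $q_j$ and holds for any $B$. Write
$$
\lang dy\rang_j=c_j\exp\Big(-\sum_{m\geq1}\mathsf t_{j,m}\psi^m\Big).
$$
Then $\omega_{g,n}$ is a sum over stable graphs $\Gamma$ of type $(g,n)$, weighted by $1/|\Aut\Gamma|$, and over labelings of the vertices by indices $j$. The summand is the integral over $\prod_w\M_{g_w,n_w}$ of the product of the following factors:
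\begin{enumerate}
\item[$\bullet$] $c_j^{\,2-2g_w-n_w}\exp\big(\sum\mathsf t_{j,m}\kappa_m\big)$ for a vertex $w$ labeled $j$,
\item[$\bullet$] the transform $\lang B\rang_j$ in one argument, for a leg at a vertex labeled $j$,
\item[$\bullet$] the transform of $B-\delta_{jj'}\,d\zeta\,d\zeta'/(\zeta-\zeta')^2$ in both arguments, for an edge joining the labels $j$ and $j'$.
\end{enumerate}
The variable of each transform is the $\psi$ class of the half--edge. For example, $\omega_{0,3}=\sum_jc_j^{-1}\xi_j^{\otimes3}$.

\subsection{Spin Hodge integrals}

\ppp
Let $\mathsf B_m$ be the Bernoulli polynomials. The series
$$
\gamma(\psi,\beta)=\exp\sum_{m\ge1}\frac{(-1)^{m+1}\mathsf B_{m+1}(\beta)}{m(m+1)}\,\psi^m
$$
is the Stirling expansion of $\Gamma(\psi^{-1}+\beta)$ divided by its leading term. It satisfies
\begin{equation}\label{gam}
\gamma(\psi,\beta)\,\gamma(-\psi,1-\beta)=1,\qquad \gamma(\psi,\beta+1)=(1+\beta\psi)\,\gamma(\psi,\beta).
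\end{equation}
Put
$$
F(\psi;\beta_1,\beta_2,\beta_3)=\gamma(\psi,\beta_1)\,\gamma\Big(\frac\psi a,\beta_2\Big)\,\gamma\Big(-\frac\psi{a+1},\beta_3\Big),
$$
and let $F_b(\psi)$ be the value at $\beta_j=\{k_jb\}$.

If $\beta_1+\beta_2+\beta_3=1$, then
\begin{equation}\label{beta}
\lang v^{\beta_1-1}(1-v)^{\beta_2-1}dv\rang_0=a^{\beta_2-\frac12}(a+1)^{\beta_3-\frac12}\,F(\psi;\beta_1,\beta_2,\beta_3).
\end{equation}
Indeed, the constant terms agree because $(d\zeta/dv)^2=(a+1)^3/a$ at $q_0$. By Laplace's method and Stirling's formula, both sides are proportional to the normalized expansion, as $\psi\to0^+$, of
$$
\int_0^1e^{x/\psi}\,v^{\beta_1-1}(1-v)^{\beta_2-1}dv=\frac{\Gamma(1/\psi+\beta_1)\,\Gamma(a/\psi+\beta_2)}{\Gamma((a+1)/\psi+1-\beta_3)}\,.
$$

\ppp
For $b\in\Z/r$, let $\alpha_j=\{k_jb\}$ and $\delta=\max(\alpha_1+\alpha_2-1,0)$. The differential
$$
\theta_b=v^{\alpha_1-1}(1-v)^{\alpha_2-1}dv,
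$$
with the positive branch at $q_0$, is single valued on $\Sigma$ and has weight $b$. Define
$$
\Theta_b=a^{\epsilon}(a+1)^{\lfloor\alpha_1+\alpha_2\rfloor}\Big(D-\frac{\delta}{a+1}\Big)\theta_b,\qquad
\vartheta_b=\sum_j\ve^{jb}\xi_j,
$$
where $\epsilon=1$ if $\alpha_2=0$ and $\epsilon=0$ otherwise.

\begin{Lemma}\label{basis}
We have
\begin{align}
\Theta_b&=a^{\frac12-\{-k_2b\}}(a+1)^{\frac12-\{-k_3b\}}\,\vartheta_b,\label{b1}\\
\lang\vartheta_b\rang_j&=-\psi^{-1}\ve^{jb}F_b(\psi).\label{b2}
\end{align}
For $m\ge1$, the residue $\Res_0X^{-m}\Theta_b$ equals $m\,C(m)$ if $b\equiv m$ and vanishes otherwise.
\end{Lemma}

\begin{proof}
By the constant term of \eqref{beta}, the two sides of \eqref{b1} have the same principal part at $q_0$. Both have weight $b$, so the same is true at every $q_j$.

Suppose $\delta=0$. The function
$$
\frac{\theta_b}{dx}=\frac{v^{\alpha_1}(1-v)^{\alpha_2}}{1-(a+1)v}
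$$
then has poles only at the $q_j$. The residue theorem for its product with $B$ shows $D\theta_b\in\cV$, and \eqref{b1} follows.

Suppose $\delta>0$. Then $\alpha_1,\alpha_2>0$, so $\Theta_b$ is regular over $0$ and $1$. Over $\infty$, the leading terms cancel and $\Theta_b=O(v^{\delta-1})\,dv/v$, which is regular as $\delta<1$. The difference of the two sides of \eqref{b1} is therefore holomorphic of weight $b$. Such a differential is the product of $\theta_b$ with a polynomial in $v$. Since $\theta_b$ has poles over $\infty$, the polynomial is zero.

By \eqref{parts} and \eqref{beta}, the transform $\lang\Theta_b\rang_0$ is proportional to
$$
\psi^{-1}\Big(1+\frac{\delta\psi}{a+1}\Big)F(\psi;\alpha_1,\alpha_2,1-\alpha_1-\alpha_2),
$$
which equals $\psi^{-1}F_b(\psi)$ by \eqref{gam}. The principal part of $\vartheta_b$ fixes the constant in \eqref{b2}.

The residue vanishes for $b\not\equiv m$ by symmetry. For $b\equiv m$ and $z=m/r$,
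$$
\Res_0X^{-m}\theta_b=r\,[v^{\lfloor z\rfloor}]\,(1-v)^{\alpha_2-1-az}=r\binom{A}{\lfloor z\rfloor},
$$
and we conclude by \eqref{parts}.
\end{proof}

\ppp
The residue theorem for $B(q,\cdot\,)\otimes B(q,\cdot\,)/dx(q)$ in the variable $q$ gives
\begin{equation}\label{fact}
(D_1+D_2)B=\sum_j\xi_j\otimes\xi_j=\frac1r\sum_b\vartheta_b\otimes\vartheta_{-b}.
\end{equation}
By \eqref{beta},
$$
\lang dy\rang_j=\ve^jc_0\,F(\psi;k_1,k_2,k_3),\qquad c_0=a^{k_2-\frac12}(a+1)^{k_3-\frac12}.
$$
In particular, $\mathsf t_m=\mathsf t_{j,m}$ does not depend on $j$. From \eqref{rank} and \eqref{b1}, we find, for all $g$ and $n$,
\begin{equation}\label{consts}
c_0^{\,2-2g-n}\,\bigotimes_i\vartheta_{-b_i}=a^{d_2}(a+1)^{d_3}\,\bigotimes_i\Theta_{-b_i}.
\end{equation}

\begin{Proposition}\label{spin}
For every triple and $2g-2+n>0$,
$$
\omega_{g,n}=r^{2-2g-n}\sum_{b}\int_{\M^r_{g,b}}\Omega\ \bigotimes_{i=1}^n\frac{1}{1-\psi_iD}\,\Theta_{-b_i}.
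$$
\end{Proposition}

\begin{proof}
Transform \eqref{fact} in one argument and use \eqref{parts} and \eqref{b2}. The leg factor in the graph sum becomes
$$
\frac1r\sum_b\ve^{jb}F_b(\psi)\,\frac1{1-\psi D}\,\vartheta_{-b}.
$$
The operator $D_1+D_2$ takes $d\zeta\,d\zeta'/(\zeta-\zeta')^2$ to $d\zeta\,d\zeta'/(\zeta\zeta')^2$. After transforming \eqref{fact} in both arguments, we obtain the edge factor
$$
\frac1r\sum_b\ve^{(j-j')b}\ \frac{1-F_b(\psi)F_{-b}(\psi')}{\psi+\psi'}\,.
$$
Each half--edge now carries a residue modulo $r$, and the two halves of an edge carry opposite residues. The sum over the label of a vertex imposes \eqref{cong} at the vertex and produces a factor $r$. The total power of $r$ is $r^{1-h^1(\Gamma)-n}$. By \eqref{consts}, the Proposition holds with the push--forward of $\mathsf c_1(1)\,\mathsf c_2(\frac1a)\,\mathsf c_3(-\frac1{a+1})$ to $\M_{g,n}$ replaced by
\begin{equation}\label{chi}
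\sum_{\Gamma,\beta}\frac{r^{2g-1-h^1(\Gamma)}}{|\Aut\Gamma|}\ \iota_{\Gamma*}\Big[\prod_we^{\sum\mathsf t_m\kappa_m}\prod_iF_{b_i}(\psi_i)\prod_e\frac{1-F_{\beta_e}(\psi)F_{-\beta_e}(\psi')}{\psi+\psi'}\Big].
\end{equation}
Here, $\iota_\Gamma$ is the gluing map, and $\beta$ runs over the assignments of residues just described.

It remains to identify the two classes. Chiodo's formula \cite{Ch} reads
\begin{multline*}
(m+1)!\ \mathrm{ch}_m(R\pi_*L_j)=\mathsf B_{m+1}(k_j)\,\kappa_m-\sum_i\mathsf B_{m+1}(\{k_jb_i\})\,\psi_i^m\\
+\frac r2\sum_{\beta\in\Z/r}\mathsf B_{m+1}(\{k_j\beta\})\ \iota_{\beta*}\frac{\psi^m-(-\psi')^m}{\psi+\psi'}\,,
\end{multline*}
where $\iota_\beta$ is the boundary map for a node with a chosen branch of type $\beta$. Also,
$$
\log\mathsf c_j(t)=\sum_{m\ge1}(-t)^m(m-1)!\ \mathrm{ch}_m(R\pi_*L_j).
$$
We add the three logarithms and exponentiate by the graph expansion of Corollary 4 of \cite{JPPZ}, which uses only the shape of Chiodo's formula. The result is \eqref{chi}.
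\end{proof}

\ppp
Let $\Res$ denote the iterated residue at the origin, taken first in $y_1$, then in $y_2$, and so on. For every triple,
\begin{equation}\label{Hres}
\Hc(\mu;u)=\sum_{g\ge0}\hbar^{2g-2+n}\,\Res\ e^{-\sum z_ix_i}\,\omega_{g,n}.
\end{equation}
The stable terms agree by Proposition \ref{spin}, Lemma \ref{basis}, and \eqref{parts}. For $(g,n)=(0,2)$, we use \eqref{fact} and \eqref{consts} in place of the Proposition. For $(g,n)=(0,1)$, we have
\begin{equation}\label{res01}
\Res_0\,e^{-zx}y\,dx=\frac1z\Res_0\,e^{-zx}dy=\frac rz\,[v^{z-k_1}]\,(1-v)^{k_2-1-az},
\end{equation}
in agreement with \eqref{unst}.

\subsection{Exchanging $x$ and $y$}

Let the triple be Euclidean. For use in Section \ref{s2}, we also allow the following data: any elliptic curve $\C/\Lat$, any $dx$ with simple poles and simple zeros, and any $\varphi=e^{cy^2}\sigma(y)$. In all cases, $B$ is given by \eqref{Bphi} and $\hat x$ by \eqref{defG}.

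Put $y_i^\pm=y_i\pm\hbar z_i/2$ and
\begin{equation}\label{defK}
K=\prod_{i=1}^n\frac{\exp\big(-z_i\,\cS(\hbar z_i\partial)\,\hat x(y_i)\big)}{\varphi(\hbar z_i)}\,dy_i\ \prod_{i<j}\frac{\varphi(y_i^+-y_j^+)\,\varphi(y_i^--y_j^-)}{\varphi(y_i^+-y_j^-)\,\varphi(y_i^--y_j^+)}\,,
\end{equation}
expanded in powers of $\hbar$. Let $K^\circ$ be the connected part, and let
$$
K_{g,n}=[\hbar^{2g-2+n}]\ e^{\sum z_ix_i}K^\circ .
$$
We have $K_{0,1}=dy/z$ and $K_{0,2}=B$. The remaining $K_{g,n}$ are polynomials in the $z_i$ whose coefficients are meromorphic multidifferentials.

\begin{Proposition}\label{swap}
For $2g-2+n>0$,
$$
\omega_{g,n}=\sum_{m_1,\dots,m_n\ge0}D_1^{m_1}\cdots D_n^{m_n}\,[z_1^{m_1}\cdots z_n^{m_n}]\,K_{g,n}.
$$
\end{Proposition}

\begin{proof}
We apply Theorem 2.8 of \cite{ABDKS} in the form of Remark 2.14 there. The theorem concerns a compact curve of any genus, with $B$ normalized on a system of $A$--cycles, and differentials $dx$, $dy$ with simple zeros, each regular and nonzero at the zeros of the other. It expresses the logarithmic recursion for $(x,y)$ through the logarithmic recursion for $(y,x)$. Since every pole of $dy$ is a pole of $dx$, the former is the ordinary recursion.

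Since $dy$ has no zeros, the stable differentials for $(y,x)$ vanish for $n\geq2$. By Definition 2.5 of \cite{ABDKS}, those with $n=1$ are the combinations of Taylor coefficients of $B$ at the points $p\in P$ with the principal parts of
$$
\rho_p\left(\cS(\hbar\partial/\rho_p)^{-1}-1\right)\log(y-p)\,dy .
$$
With our signs, their generating series is thus $(\hat x-x)\,dy$.

In this situation, the theorem asserts the stated identity with $K^\circ$ given by a sum over connected multigraphs on the vertices $1,\dots,n$, weighted by inverse automorphism factors. The vertex $i$ contributes
$$
(\hbar z_i)^{-1}\exp\big(-z_i\,\cS(\hbar z_i\partial)\,\hat x(y_i)\big)\,dy_i,
$$
and an edge from $i$ to $j$ contributes
$$
\int_{y_i^-}^{y_i^+}\!\!\int_{y_j^-}^{y_j^+}\Big(B-\delta_{ij}\frac{dy\,dy'}{(y-y')^2}\Big).
$$
Multiple edges exponentiate. By \eqref{Bphi}, the edges with $i\ne j$ yield the cross--ratios in \eqref{defK}, and the loops yield $\hbar z_i/\varphi(\hbar z_i)$.

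Finally, we remove the normalization of $B$ in genus $1$. For $\varphi=e^{cy^2}\sigma$, both sides of the identity are polynomials in $c$. Each primitive vector of $\Lat$ is an $A$--cycle on which $B$ is normalized for one value of $c$. By Legendre's relation, nonproportional vectors give different values. The identity holds for infinitely many $c$, hence for all.
\end{proof}

By Proposition \ref{swap}, \eqref{parts}, and the first equality in \eqref{res01}, the right side of \eqref{Hres} equals $\Res K^\circ$. Therefore,
\begin{equation}\label{HK}
\Hb(\mu;u)=\Res K,\qquad z_i=\mu_i/r .
\end{equation}

\subsection{Border strips}\label{sstrips}

\ppp
Let $\cC$ be the multiset of size $|\mu|$ formed by the $n$ strings
$$
y_i+ju,\qquad j=-\tfrac{\mu_i-1}2,\ -\tfrac{\mu_i-3}2,\ \dots,\ \tfrac{\mu_i-1}2 .
$$
For a partition $\lambda$, let $\cC_\lambda=\{u\,c(\square):\square\in\lambda\}$. With $y_i^\pm=y_i\pm\mu_iu/2$, define
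$$
K^{\rm rat}=\prod_{c\in\cC}\frac1c\ \prod_i\frac{dy_i}{\mu_iu}\ \prod_{i<j}\frac{(y_i^+-y_j^+)(y_i^--y_j^-)}{(y_i^+-y_j^-)(y_i^--y_j^+)}\,.
$$
The next Lemma is a form of the Frobenius character formula.

\begin{Lemma}\label{strips}
Let $\cF$ be a power series in $u$ and in $|\mu|$ further variables, symmetric in the latter. Then
$$
\Res\ K^{\rm rat}\,\cF(\cC)=\sum_{|\lambda|=|\mu|}\chi^\lambda_\mu\ \frac{\cF(\cC_\lambda)}{\prod_{\square\in\lambda}u\,h(\square)}\,.
$$
\end{Lemma}

\begin{proof}
By homogeneity, we may assume $\cF$ is a polynomial and $u=1$. The residue is then an integral over circles $1\ll|y_1|\ll\dots\ll|y_n|$. We integrate the variables in order.

Suppose the strings already integrated form $\cC_\lambda$, and the next string has center $y$ and length $m$. Choose $N\ge|\lambda|+m$, and put
$$
n_i=\lambda_i+N-i,\qquad w=y-\tfrac m2+N-\tfrac12 .
$$
The factors involving later variables have no poles inside the contour. The other factors of $K^{\rm rat}$ attached to $y$ telescope to
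$$
\frac{dw}{m\,(w+1)\cdots(w+m)}\ \prod_{i=1}^N\frac{w+m-n_i}{w-n_i}\,.
$$
Since $0,\dots,m-1$ occur among the $n_i$, the only poles are at the points $w=n_k$. The residue there is
$$
\frac{n_k!}{(n_k+m)!}\ \prod_{i\ne k}\frac{n_k+m-n_i}{n_k-n_i}\,.
$$
It vanishes if $n_k+m$ is one of the $n_i$. Otherwise, replacing $n_k$ by $n_k+m$ adds a border strip of size $m$ to $\lambda$, and the string consists of the contents of the strip. Let $\nu$ be the new partition. Since
$$
\prod_{\square\in\lambda}h(\square)^{-1}=\prod_{i<j}(n_i-n_j)\Big/\prod_i n_i!\,,
$$
the residue equals $(-1)^{\mathrm{height}(\nu/\lambda)}\prod_\lambda h\big/\prod_\nu h$. The Lemma now follows from the Murnaghan--Nakayama rule \cite{Ma}.
\end{proof}

\ppp
From \eqref{defG} and the identity $\mu_i\,\cS(\mu_iu\partial)=\cS(u\partial)\sum_je^{ju\partial}$, we see that the product of the exponentials in \eqref{defK} is $\prod_{c\in\cC}G(c)/\varphi(c)$. Write $\varphi(y)=y\,e^{f(y)}$, where $f$ is even and $f(0)=0$. Telescoping along the strings gives $K=K^{\rm rat}\cF(\cC)$ with
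$$
\log\cF=\sum_{c\in\cC}\big(\log G(c)-f(c)\big)+\frac12\sum_{c,c'\in\cC}\big(2f(c-c')-f(c-c'+u)-f(c-c'-u)\big).
$$
Let $V(q)=\sum_{\square\in\lambda}q^{c(\square)}$. The formula for the tangent character of the Hilbert scheme of the plane \cite{N} specializes to
$$
\sum_{\square\in\lambda}\big(q^{h(\square)}+q^{-h(\square)}\big)=V(q)+V(q^{-1})-(2-q-q^{-1})\,V(q)\,V(q^{-1}).
$$
After applying the linear map $q^m\mapsto f(mu)$, we obtain
$$
\cF(\cC_\lambda)=\prod_{\square\in\lambda}G(u\,c(\square))\,e^{-f(u\,h(\square))}.
$$
Equation \eqref{HK} and Lemma \ref{strips} complete the proof of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{sharp}}\label{ssharp}

\ppp
The triple and the number $a\neq0,-1$ are now arbitrary. The unstable terms of \eqref{Hres} are identities of rational functions of $a$, so they remain valid.

We first write $\Hb$ in the form of Lemma \ref{strips}. This step is a formal version of the $x$--$y$ exchange. Given symmetric power series $\Phi_{g,n}(y_1,\dots,y_n)$ for $g\ge0$ and $n\ge1$, set
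\begin{equation}\label{many}
\cF(\cC)=\exp\sum_{g,n}\frac{u^{2g-2+2n}}{n!}\sum_{c_1,\dots,c_n\in\cC}\Phi_{g,n}(c_1,\dots,c_n).
\end{equation}
For $n'$ strings, group the factors of $K^{\rm rat}\cF$ by the set $S$ of strings they involve:
$$
K^{\rm rat}\cF=\prod_iU_i\prod_{|S|\ge2}(1+U_S),\qquad
U_i=\frac{\big(y_ie^{-\Phi_{0,1}(y_i)}\big)^{-\mu_i}}{\mu_iu}\,dy_i+O(u),\qquad U_S=O(u^{2|S|-2}).
$$
The connected part is a sum over connected hypergraphs and contains only the powers $u^{2g'-2+n'}$ with $g'\ge0$.

A term of $\Phi_{g,n}$ which meets $k$ strings must be accompanied by factors of order at least $u^{2(n'-k)}$. It contributes only if $g'\ge g+n-k$. Since $k\le\min(n,n')$, we have $2g'+n'\ge2g+n$, with equality only for $(g',n')=(g,n)$.

Choose $\Phi_{0,1}$ so that $ye^{-\Phi_{0,1}}=X$. By \eqref{res01}, the term of type $(0,1)$ then matches that of $\Hc$. For any other $(g,n)$, the series $\Phi_{g,n}$ enters the term of type $(g,n)$ as
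$$
\Res\ \Phi_{g,n}\prod X_i^{-\mu_i}dy_i .
$$
These residues are the Taylor coefficients of $\Phi_{g,n}\prod dy_i$ in the coordinate $X$, and may be prescribed at will. By induction on $2g+n$, we can choose all $\Phi_{g,n}$ so that $\Res K^{\rm rat}\cF=\Hb(\mu;u)$ for every $\mu$. In type $(0,2)$, equation \eqref{Hres} forces
\begin{equation}\label{B02}
B=\Big(\frac1{(y_1-y_2)^2}+\Phi_{0,2}(y_1,y_2)\Big)dy_1\,dy_2 .
\end{equation}

\ppp
By Lemma \ref{strips}, the hypothesis of the Theorem, and the orthogonality of characters, $\cF(\cC_\lambda)$ is a product of functions of the hooks and the contents of $\lambda$. Let $\cF_{i,j}$ be its value on the hook diagram with contents $-j,\dots,i$. The hook lengths of this diagram are $1,\dots,i$ and $1,\dots,j$ and $i+j+1$. Hence,
$$
\log\frac{\cF_{i,j}\,\cF_{i-1,j-1}}{\cF_{i-1,j}\,\cF_{i,j-1}},\qquad i,j\ge1,
$$
depends only on $i+j$.

On the other hand, this logarithm is the part of the exponent in \eqref{many} coming from tuples which contain both $ui$ and $-uj$. Its $u^k$ coefficient is a polynomial in $i$ and $j$. At most $n-2$ entries of a tuple are summed over, so the contribution of $\Phi_{g,n}$ has degree at most $k-2g-n$. The part of degree $k-2$ comes from $u^2\Phi_{0,2}(ui,-uj)$ alone. We conclude that $\Phi_{0,2}$ is a function of $y_1-y_2$.

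By \eqref{B02}, the identity
$$
d_1\frac{B}{dy_1}+d_2\frac{B}{dy_2}=0
$$
holds near the origin, and therefore on $\Sigma\times\Sigma$. Suppose $dy$ vanishes at a point $q$. The differential $B(q,\cdot\,)$ is not identically zero. For a general second argument, the first summand has a pole at $q$ and the second is regular there. This is impossible, so $dy$ has no zeros and the triple is Euclidean. \qed

\section{Variation of the modulus}\label{s2}

\subsection{The heat flow}

\ppp
Let the triple be elliptic, and let $\tau=rt$. The quasi--periods of $\sigma'/\sigma$ define a homomorphism $\eta:\Lat\to\C$. Each $\sigma_p$ is an eigenfunction of the operators
$$
\exp\big(\gamma\,\partial-\eta(\gamma)\,y\big),\qquad\gamma\in\Lat .
$$
Since $\sigma_p$ is entire of order $2$ and finite type, $e^{\tau\partial^2/2}\sigma_p$ converges for small $\tau$. We denote it again by $\sigma_p$.

Conjugation by $e^{\tau\partial^2/2}$ takes $y$ to $y+\tau\partial$. Hence, $\sigma_p$ is now a theta function for the lattice
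$$
\Lat_\tau=\{\gamma-\tau\eta(\gamma):\gamma\in\Lat\},
$$
with one zero $p(\tau)$ modulo $\Lat_\tau$. Write $l_p=\log\sigma_p$, and use primes and dots for the derivatives in $y$ and $\tau$. The quasi--periods of $l_p'$ are still $\eta(\gamma)$. It follows that
\begin{equation}\label{lp}
l_p''(y)=l_0''(y-p(\tau)),\qquad \dot l_p=\tfrac12\big(l_p''+l_p'^{\,2}\big).
\end{equation}

The function $\sigma_0$ remains odd, and $\sum\rho_p=0$. Define $x$ by \eqref{xsig}, and $B$ by \eqref{Bphi} with $\varphi=\sigma_0/\sigma_0'(0)$. For small $\tau$, Proposition \ref{swap} and Section \ref{sstrips} apply to the resulting spectral curve $\C/\Lat_\tau$. The constant $\sigma_0'(0)$ cancels in the ratio $G/\varphi$. To prove Theorem \ref{heat}, it suffices to show
\begin{equation}\label{goal}
\Hc(\mu;u,t)=\sum_{g\ge0}\hbar^{2g-2+n}\,\Res\ e^{-\sum z_ix_i}\,\omega_{g,n}(\tau).
\end{equation}

\ppp
A differential without residues is {\em normalized} if its periods are proportional to $\eta$. The bidifferential $B$ is normalized in each argument, while $dy$ is not normalized. So $\cV$ consists of all normalized differentials with poles only at the $q_j$.

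Let $J=\dot x/x'$. By \eqref{lp}, translation by a period adds $\eta\, x'$ to $\dot x$, and so adds $\eta$ to $J$. The poles of $J$ are simple and lie at the $q_j$. Differentiation at fixed $x$,
$$
\nabla=\partial_\tau-J\,\partial,
$$
is therefore defined on the family of curves. It acts on multidifferentials through all arguments and preserves $\cV$.

Near each $q_j$, choose a holomorphic function $f$ with
$$
df=\nabla\omega_{0,1}=-J\,dx=-\dot x\,dy .
$$
Define a linear function on $\cV$ by $\ell(\theta)=\sum_j\Res_{q_j}f\,\theta$.

\subsection{Derivatives of the differentials}

\ppp
The first Lemma is a case of the variational formula of \cite{EO}. We include a proof.

\begin{Lemma}\label{var}
For $(g,n)\ne(0,1)$, we have $\nabla\omega_{g,n}=\ell\,\omega_{g,n+1}$, where $\ell$ acts on the last argument.
\end{Lemma}

\begin{proof}
The expressions \eqref{loop1} and \eqref{loop2} are holomorphic functions of $x(q)$ and $\tau$, so they remain regular after $\nabla$ is applied. Next, take the same expressions for $(g,n+1)$, multiply by $f$ in the last argument, and integrate over small circles around the $q_j$, with $q$ and $\bar q$ inside. The results are regular as well. The integration takes $B(q,\cdot\,)$ to $df(q)=\nabla\omega_{0,1}$ and acts by $\ell$ on every stable factor.

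Let $\Delta=\nabla\omega_{g,n}-\ell\,\omega_{g,n+1}$. We subtract and use induction on $2g+n$. The quotients
$$
\frac{\Delta(q)+\Delta(\bar q)}{dx},\qquad\frac{y(\bar q)\,\Delta(q)+y(q)\,\Delta(\bar q)}{dx}
$$
are then regular at $q_j$. Since $y(q)-y(\bar q)$ and $dx$ both have simple zeros, $\Delta$ is regular at $q_j$. There are no other poles, because $\nabla$ annihilates the singular part $dx_1dx_2/(x_1-x_2)^2$ of $B$. As $\Delta$ is normalized, it vanishes.
\end{proof}

\ppp
In order to iterate Lemma \ref{var}, we need the heat equation.

\begin{Lemma}\label{flat}
We have $\nabla^2\omega_{0,1}=\ell^{\otimes2}\omega_{0,3}$. For every holomorphic family $\theta\in\cV$, we have $\partial_\tau\,\ell(\theta)=\ell(\nabla\theta)$.
\end{Lemma}

\begin{proof}
By definition,
$$
-\nabla^2\omega_{0,1}=\big(\ddot x-(\dot x^2/x')'\big)\,dy .
$$
By \eqref{lp} and $\sum\rho_p=0$, the differential $\sum\rho_p\,l_p''^{\,2}\,dy$ has no residues and no periods. It equals $d\Psi$ for an elliptic function $\Psi$. Differentiation of the heat equation gives
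$$
\ddot l_p=\big(\tfrac12\dot l_p'+\tfrac12l_p'l_p''+\tfrac13l_p'^{\,3}\big)'-\tfrac12l_p''^{\,2}.
$$
Hence, $\nabla^2\omega_{0,1}=-d\,\Xi$, where
$$
\Xi=\tfrac12\dot x'+\sum_p\rho_p\big(\tfrac12l_p'l_p''+\tfrac13l_p'^{\,3}\big)-\tfrac12\Psi-\frac{\dot x^2}{x'}\,.
$$
Translation by a period changes $\Xi$ by
$$
\eta\,\Big(x''+\sum\rho_p\,l_p'^{\,2}-2\dot x\Big)=0 .
$$
At the points $p(\tau)$, the differential $d\,\Xi=(\nabla J)\,dx$ has at most simple poles. Being exact, it has none. Thus, $\Xi$ is an elliptic function with poles only at the $q_j$.

The principal part of $-\Xi$ at $q_j$ is that of $\dot x^2/x'$, namely $-c_j\dot x(q_j)^2/\zeta$. Also, $\ell(\xi_j)=-c_j\dot x(q_j)$. So
$$
-d\,\Xi=\sum_jc_j\,\dot x(q_j)^2\,\xi_j=\ell^{\otimes2}\omega_{0,3}.
$$
Near each $q_j$, the function $\nabla f+\Xi$ is constant. Therefore,
$$
\partial_\tau\,\ell(\theta)-\ell(\nabla\theta)=\sum_j\Res_{q_j}(\nabla f)\,\theta=-\sum_j\Res_{q_j}\Xi\,\theta=0
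$$
by the residue theorem.
\end{proof}

\ppp
We now identify $\ell$ with the insertion of a marking.

\begin{Lemma}\label{ins}
At $\tau=0$, the number $\ell(D^m\Theta_b)$ equals $1$ if $m=0$ and $b=1$, and vanishes otherwise.
\end{Lemma}

\begin{proof}
Let $\theta\in\cV$ or $\theta=dy$, and let $\gamma_1,\gamma_2$ be an oriented basis of $\Lat$. We integrate by parts, and then integrate around a period parallelogram:
$$
\ell(D\theta)=\sum_j\Res_{q_j}J\,\theta=\frac1{2\pi i}\Big(\eta(\gamma_1)\int_{\gamma_2}\theta-\eta(\gamma_2)\int_{\gamma_1}\theta\Big).
$$
The right side vanishes for $\theta\in\cV$, which settles the case $m>0$. For $\theta=dy$, it equals $1$ by Legendre's relation, and $D\,dy=\Theta_1$. Finally, $\sigma_{\ve p}(\ve y)$ is proportional to $\sigma_p(y)$ and $\rho_{\ve p}=\rho_p$. By \eqref{lp}, $df$ has weight $-1$, so $\ell(\Theta_b)=0$ for $b\ne1$.
\end{proof}

\subsection{Proof of Theorem \ref{heat}}

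By Lemmas \ref{var} and \ref{flat},
$$
\nabla^m\omega_{g,n}=\ell^{\otimes m}\,\omega_{g,n+m}\qquad\text{if}\quad 2g-2+n+m>0 .
$$
Since $\nabla x=0$, the $\tau$ derivatives of the right side of \eqref{goal} are computed by $\nabla$. At $\tau=0$, we apply Proposition \ref{spin} and Lemma \ref{ins}. Each $\ell$ selects a marking of type $-1$ without $\psi$ classes, and the factor $r^{-m}$ converts $\tau^m$ to $t^m$. The stable terms of \eqref{goal} therefore agree.

The terms with $m=0$ agree by \eqref{Hres}. Only $(g,n,m)=(0,1,1)$ remains. By comparison of principal parts, and then by \eqref{fact} and \eqref{b1},
$$
D\,\nabla\omega_{0,1}=-dJ=\sum_j\ell(\xi_j)\,\xi_j=\frac1r\,\Theta_{-1}.
$$
The coefficient of $t/u$ on the right side of \eqref{goal} is thus $C(\mu_1)$ if $\mu_1\equiv-1$, and $0$ otherwise. Here $d_2=d_3=0$, so the value agrees with \eqref{unst}. \qed

\section{Further evaluations}\label{s3}

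\subsection{Several partitions}

Let the triple be Euclidean and $a>0$. Theorem \ref{main} uses only the point $0\in P$. For each $p\in P$, fix a branch of the local coordinate $e^{x/\rho_p}$, and put
$$
u_p=\frac{\hbar}{\rho_p},\qquad G_p(y)=\varphi(y)\exp\Big(-\frac1{\rho_p}\,\cS(u_p\partial)\,\hat x(p+y)\Big).
$$
Let $\vec\mu=(\mu^p)_{p\in P}$ be a collection of partitions. List all the parts as $\mu_1,\dots,\mu_n$, with $\mu_i$ placed at $p(i)$, and let $z_i=\mu_i/\rho_{p(i)}$. Define
$$
\Hc(\vec\mu;u)=\sum_{g,\,b}u^{2g-2+n}\,\prod_i\Res_{p(i)}\big(e^{-z_ix}\Theta_{-b_i}\big)\int_{\M^r_{g,b}}\frac{\Omega}{\prod(1-z_i\psi_i)}\,.
$$
The residues are computed by the binomial theorem, as in Lemma \ref{basis}. The unstable terms are the corresponding residues of $\hbar^{-1}y\,dx$ and $B$.

\begin{Theorem}
We have
$$
\Hb(\vec\mu;u)=\sum_{|\lambda^p|=|\mu^p|}\ \prod_{p}\Big(\chi^{\lambda^p}_{\mu^p}\prod_{\square\in\lambda^p}\frac{G_p(u_pc(\square))}{\varphi(u_ph(\square))}\Big)\prod_{\{p,p'\}}N_{p,p'},
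$$
where the last product is over unordered pairs of distinct points of $P$,
$$
N_{p,p'}=\prod_{\square\in\lambda^p,\ \square'\in\lambda^{p'}}\frac{\varphi\big(w+\frac{u_p-u_{p'}}2\big)\,\varphi\big(w-\frac{u_p-u_{p'}}2\big)}{\varphi\big(w+\frac{u_p+u_{p'}}2\big)\,\varphi\big(w-\frac{u_p+u_{p'}}2\big)}\,,
$$
and $w=p-p'+u_pc(\square)-u_{p'}c(\square')$.
\end{Theorem}

\begin{proof}
By Propositions \ref{spin} and \ref{swap}, the left side is the iterated residue of $K$ at the points $y_i=p(i)$. The variables placed at $p$ form strings of step $u_p$, and the factors involving only these variables are treated as in Section \ref{sstrips}. The cross--ratios between different points $p$ and $p'$ are regular. They telescope to the product of the fractions in $N_{p,p'}$ over pairs of elements of the strings, with $w$ the difference of the pair. This product is symmetric in the elements at each point, so Lemma \ref{strips} applies to one point after another.
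\end{proof}

For the triple $(1,1,1)$, there are three partitions, one for each of the weights $1,a,-a-1$. The result is an elliptic counterpart of the topological vertex.

\subsection{Arbitrary descendents}

Now let the $z_i$ be variables. For $b\in\Z/r$, define
$$
\mathsf P_b\,\theta=\frac1r\sum_j\frac{\lang\theta\rang_j}{\lang\Theta_{-b}\rang_j}\bigg|_{\psi=-1/z}.
$$
The denominators are the explicit Stirling series of Lemma \ref{basis}. For multidifferentials, we apply $\mathsf P_{b_1}$ with $z=z_1$ in the first argument, then $\mathsf P_{b_2}$ with $z=z_2$ in the second, and so on.

\begin{Theorem}
For every Euclidean triple, every $b$, and $2g-2+n>0$,
$$
\int_{\M^r_{g,b}}\frac{\Omega}{\prod(1-z_i\psi_i)}=r^{2g-2+n}\ \mathsf P_{b_n}\cdots\mathsf P_{b_1}\,K_{g,n}.
$$
\end{Theorem}

\begin{proof}
By \eqref{parts} and \eqref{b2}, we have $\mathsf P_bD=z\,\mathsf P_b$ and $\mathsf P_b\Theta_{-b'}=\delta_{bb'}$. Apply the operators to the two expressions for $\omega_{g,n}$ in Propositions \ref{spin} and \ref{swap}.
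\end{proof}

Every special cubic spin Hodge integral of a Euclidean triple is thus a coefficient of a formal Gaussian integral of the product \eqref{defK}. For $r=1$, formulas of this type are due to Hock \cite{H}, see also \cite{ABDKS}.

\end{document}
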